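\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Operator-valued symbols]{Commutators with operator-valued symbols and the Nehari--Page theorem in several variables}
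\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove operator-valued versions of the commutator theorem and the factorization theorem of Coifman, Rochberg and Weiss. If the commutators of an operator-valued function $B$ with the Riesz transforms are bounded, then on every proper convex cone $\widehat B$ agrees with the Fourier transform of a bounded operator-valued function. The estimate can be reversed up to the difference between a weak $L^1$ norm and an $L^1$ norm in the aperture of the cone. On the unit ball of $\C^n$, a Hankel form with an operator-valued symbol is bounded if and only if it has a bounded symbol. Equivalently, every $H^1$ function with trace class values is a product of two $H^2$ functions with Hilbert--Schmidt values. This extends the theorems of Page and Sarason from one variable to several.
\end{abstract}

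\maketitle

\section{Introduction}
For a function $B$ on $\R^n$ and a singular integral operator $T$, consider the commutator
\[
[B,T]f=B\,Tf-T(Bf).
\]
In this paper the values of $B$ act on $\ell^2$, and the commutator acts on $L^2(\R^n;\ell^2)$. We ask what its boundedness says about $B$. For $N\times N$ matrices, this means that we look for estimates that are independent of $N$.

For scalar symbols the answer is $\BMO$, by the work of Coifman, Rochberg and Weiss \cite{CRW}, Janson \cite{J} and Uchiyama \cite{U}. The median method and approximate weak factorization \cite{LOR,Hyt} extend the lower bound to non-degenerate kernels. J.~Li and K.~Li \cite{LL} recently passed from real to complex symbols for commutators of all orders. All these methods estimate a mean oscillation.

For operator-valued symbols, mean oscillation no longer gives the answer. The natural oscillation condition is that $Bv$ and $B^*v$ belong to $\BMO$ uniformly over unit vectors $v$. It controls the commutator with the Hilbert transform only up to a factor $\log N$ \cite{Pe}, and growth in $N$ cannot be avoided; see \cite{NPTV}. Characterizations for matrix symbols, such as those in \cite{LLSW}, have constants that depend on $N$.

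In one variable the correct answer is Page's extension \cite{Pa} of Nehari's theorem \cite{N}: the Fourier transform of $B$ must agree on each half-line with that of a bounded operator-valued function. Its dual form is Sarason's factorization $H^1(S_1)=H^2(S_2)\cdot H^2(S_2)$ on the disc \cite{Sa}. The usual proofs use commutant lifting or outer functions, and both are tools of one complex variable. In the scalar case \cite{CRW} replaces them by $H^1$--$\BMO$ duality, which loses the independence of $N$. As far as we know, no version of Page's theorem was available for the Riesz transforms or for the ball. We prove both.

To state the results we need some notation. Let $B$ be an infinite matrix whose entries belong to $\BMO(\R^n)$; by the scalar theorem this is no restriction. We regard $[B,T]$ as a form on functions that have finitely many non-zero components and Fourier transform in $C_c^\infty(\R^n\setminus\{0\})$. For a unit vector $v$ and $0<r<1$ put
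\[
\Gamma(v,r)=\{\xi\in\R^n: v\cdot\xi>r|\xi|\},
\]
and define
\[
\omega_B(r)=\sup_{|v|=1}\ \inf\big\{\|\Phi\|_\infty:\ \Phi\in L^\infty(\R^n;\mathcal B(\ell^2)),\ \widehat\Phi=\widehat B\text{ on }\Gamma(v,r)\big\}.
\]
Let $R_1,\dots,R_n$ be the Riesz transforms. For $t\in\R^n$ let $U_t$ be the singular integral with multiplier $e^{it\cdot\xi/|\xi|}$. Here is the first main result.

\begin{thm}\label{thm:riesz}
With constants depending only on $n$,
\begin{equation}\label{eq:riesz}
\sup_{0<r<1}r\,\omega_B(r)\lesssim\max_j\|[B,R_j]\|_{L^2\to L^2}\lesssim\int_0^1\omega_B(r)\ud r .
\end{equation}
For $0<s<1$, with constants depending only on $n$ and $s$,
\begin{equation}\label{eq:group}
\sup_{t\ne0}|t|^{-s}\|[B,U_t]\|_{L^2\to L^2}\sim\sup_{0<r<1}r^s\omega_B(r).
\end{equation}
\end{thm}

The lower bounds for the commutators are the substance of the theorem. When $n=1$ the function $\omega_B$ is constant, and \eqref{eq:riesz} is Page's theorem up to constants. When $n\ge2$ the two sides of \eqref{eq:riesz} are the weak $L^1$ norm and the $L^1$ norm of $\omega_B$. We do not close this gap, which is absent from \eqref{eq:group}.

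On the ball the answer is complete. Let $\mathbb B_n\subset\C^n$ be the unit ball and $\sigma$ the normalized measure on its boundary. A holomorphic function $B:\mathbb B_n\to\mathcal B(\ell^2)$ defines the Hankel form
\[
\mathsf H_B(f,g)=\lim_{r\to1}\int\big\langle B(r\zeta)\overline{g(\zeta)},f(\zeta)\big\rangle\ud\sigma(\zeta)
\]
on $\ell^2$-valued holomorphic polynomials. Its norm on $H^2(\mathbb B_n;\ell^2)\times H^2(\mathbb B_n;\ell^2)$ is denoted by $\|\mathsf H_B\|$. Here $H^p(\mathbb B_n;E)$ is the closure of the holomorphic polynomials in $L^p(\sigma;E)$. We write $S_1$ and $S_2$ for the trace class and the Hilbert--Schmidt class on $\ell^2$. The second main result is as follows.

\begin{thm}\label{thm:ball}
The form $\mathsf H_B$ is bounded if and only if $B$ is the Szeg\H o projection of some $\Phi\in L^\infty(\sigma;\mathcal B(\ell^2))$, and
\[
\|\mathsf H_B\|\le\inf\|\Phi\|_\infty\le C_n\|\mathsf H_B\|.
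\]
Every $h\in H^1(\mathbb B_n;S_1)$ is a product $h=h_1h_2$ with
\[
\|h_1\|_{H^2(\mathbb B_n;S_2)}\|h_2\|_{H^2(\mathbb B_n;S_2)}\le C_n\|h\|_{H^1(\mathbb B_n;S_1)}.
\]
\end{thm}

Both theorems follow from one estimate, Proposition \ref{prop:main}, and we now describe its proof. A Hankel operator $\cH$ is essentially a paraproduct plus an adjoint paraproduct. Separating the two is a triangular truncation, and this is where dependence on $N$ enters. We use instead the triangular \emph{factorization} of $I-\cH$ in the order of scales, which is bounded, and we show that the factor is again a paraproduct up to harmless terms. We then test this factorization on the positive matrix
\[
\rho=\begin{pmatrix}(hh^*)^{1/2}&h\\ h^*&(h^*h)^{1/2}\end{pmatrix},\qquad h\text{ holomorphic},
\]
which is pluriharmonic up to an error that is integrable in the trace norm. The one term that we cannot bound directly comes with a favourable sign.

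Several ingredients are classical. Triangular factorization is the subject of \cite{GK}, locality of inverses is obtained by conjugation with weights as in \cite{CT}, and reading off a paraproduct from the action on constants is the idea of the $T1$ theorem \cite{DJ}. Lemma \ref{lem:matrix} is a form of the complex convexity of $S_1$, whose connection with factorization was developed by Haagerup and Pisier \cite{HP}.

\medskip
\noindent\textbf{Notations and conventions.}
The operator, trace and Hilbert--Schmidt norms of a matrix $a$ are $|a|$, $|a|_1$ and $|a|_2$. For matrix functions, $\|h\|_1=\int|h|_1$ and $\langle h,B\rangle=\int\tr(hB^*)$, and operators act on them column by column. The space $L^\infty(\mathcal B(\ell^2))$ consists of weak$^*$ measurable functions and is the dual of $L^1(S_1)$. Implicit constants never depend on the size of the matrices.

\section{Preliminaries}

\subsection{Two domains}
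We treat the following two settings together.

\smallskip\noindent
(T) \emph{The tube.} Let $\Gamma\subset\R^n\setminus\{0\}$ be an open convex cone, and let $\Gamma_0\subset\Gamma\cup\{0\}$ be a closed convex cone with non-empty interior. Put
\[
Y=\{y: y\cdot\xi>0\text{ for all }\xi\in\Gamma_0\setminus\{0\}\},\qquad\Omega=\R^n+iY,
\]
and fix $y_0\in Y$. The group $G=\R^n$ acts by translations. Set $\delta_tz=tz$, $q=2$ and $\mathcal I=\{1,\dots,n\}$. For $\theta\in C_c^\infty(\Gamma)$ let $\theta(D)$ be the Fourier multiplier.

\smallskip\noindent
(S) \emph{The Siegel domain.} Let $n\ge2$ and $\Omega=\{z=(z',w):\im w>|z'|^2\}$. The Heisenberg group $G=\C^{n-1}\times\R$ acts by
\[
(a,s)(z',w)=(z'+a,\ w+s+2iz'\cdot\bar a+i|a|^2).
\]
Set $\delta_tz=(tz',t^2w)$, $q=4$, $\mathcal I=\{n\}$, $y_0=(0,\dots,0,1)$, $Y=(0,\infty)y_0$, $\Gamma=(0,\infty)$ and $\Gamma_0=[0,\infty)$. For $\theta\in C_c^\infty(\Gamma)$ let $\theta(D)$ be the Szeg\H o projection followed by the multiplier $\theta$ in the variable $s$. It is the convolution with
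\[
c_n\int_0^\infty\theta(\xi)\,\xi^{n-1}e^{i\xi(s+i|a|^2)}\ud\xi ;
\]
see \cite[Chapter XII]{St}.

\smallskip
In both settings we identify $x\in G$ with the boundary point $x0$. Each $z\in\Omega$ is uniquely of the form $x(iy)$ with $y\in Y$, and we call $y$ its height. The group acts by affine holomorphic maps that preserve volume and height. These maps commute with $\partial_\alpha=\partial/\partial z_\alpha$ for $\alpha\in\mathcal I$. Let $d$ be the Euclidean or the left-invariant Kor\'anyi metric on $G$. Its balls of radius $r$ have measure $cr^m$. The set $\Omega'=\overline\Omega+iy_0$ is convex and $G$-invariant, and $\delta_2\Omega'\subset\Omega'$. For a function $F$ on $\Omega$ we write
\[
F^{x,j}(z)=F(x\,\delta_{2^{-j}}z),\qquad x\in G,\ j\in\mathbb Z .
\]

A \emph{test function} is a Schwartz function $f$ on $G$ such that $\theta(D)f=f$ for some $\theta\in C_c^\infty(\Gamma)$. Its spectrum is the support of its Fourier transform, taken in $s$ in setting (S). Products of test functions are test functions, and spectra add. A test function with spectrum in $\Gamma_0$ extends to a bounded holomorphic function on $\Omega$. If $K_\theta$ is the kernel of $\theta(D)$, then $K_\theta(\cdot,x)$ is a test function. We abbreviate $\theta_j=\theta(q^{-j}D)$.

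We can now state the main estimate. It is proved in Section \ref{sec:main}.

\begin{prop}\label{prop:main}
Let $B$ be an $N\times N$ matrix function on $G$ whose local $L^1$ norms grow at most polynomially. Suppose that
\begin{equation}\label{eq:hyp}
\Big|\int_G\langle B\bar g,f\rangle\Big|\le\eps\|f\|_{L^2}\|g\|_{L^2}
\end{equation}
for all $\C^N$-valued test functions $f,g$. Then $|\langle h,B\rangle|\le C\eps\|h\|_1$ for every matrix test function $h$ with spectrum in $\Gamma_0$. The constant depends only on $n$, $\Gamma$ and $\Gamma_0$.
\end{prop}

In setting (T) the proof uses the room between $\Gamma_0$ and $\Gamma$. In particular it says nothing about the Nehari problem on the bidisc \cite{FL,HTV}.

\subsection{The modulus of a holomorphic matrix function}
Let $H$ be a holomorphic function whose values are invertible matrices. Put
\[
P=(HH^*)^{1/2},\quad Q=(H^*H)^{1/2},\quad
\rho=\begin{pmatrix}P&H\\H^*&Q\end{pmatrix},\quad
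X_\alpha=\begin{pmatrix}0&\Lambda_\alpha\\0&0\end{pmatrix},
\]
where $\Lambda_\alpha$ is the unique solution of $P\Lambda_\alpha+\Lambda_\alpha Q=\partial_\alpha H$. The polar decomposition shows that $\rho\ge0$ and $PH=HQ$. Define
\[
\cE[H]=\sum_{\alpha=1}^n\big(|X_\alpha\rho^{1/2}|_2^2+|X_\alpha^*\rho^{1/2}|_2^2\big)
=\sum_{\alpha=1}^n\tr(\Lambda_\alpha Q\Lambda_\alpha^*+\Lambda_\alpha^*P\Lambda_\alpha).
\]

\begin{lem}\label{lem:matrix}
We have
\[
\partial_\alpha\rho=X_\alpha\rho+\rho X_\alpha,\qquad\Delta|H|_1=2\cE[H],\qquad|\partial_\alpha\bar\partial_\beta\rho|_1\lesssim\cE[H].
\]
Moreover, for each constant matrix $a$, the function $u=|a\rho^{1/2}|_2$ is locally Lipschitz and $|\nabla u|\lesssim|a|\,\cE[H]^{1/2}$.
\end{lem}

\begin{proof}
By polarization it suffices to consider one complex variable. Differentiating $Q^2=H^*H$ gives $Q\,\partial Q+\partial Q\,Q=H^*H'$, whose unique solution is $\partial Q=H^*\Lambda$. Likewise $\partial P=\Lambda H^*$. This proves the first formula. It yields $|\nabla u^2|\lesssim|a|\,\cE^{1/2}u$, and hence the last assertion.

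Differentiating once more, we get
\begin{align*}
Q\,\partial\bar\partial Q+\partial\bar\partial Q\,Q
&=H'^*H'-\Lambda^*P^2\Lambda-H^*\Lambda\Lambda^*H\\
&=Q\Lambda^*P\Lambda+\Lambda^*P\Lambda Q+Q\Lambda^*\Lambda Q-H^*\Lambda\Lambda^*H .
\end{align*}
The inverse of $a\mapsto Qa+aQ$ is $\mathcal L(a)=\int_0^\infty e^{-tQ}ae^{-tQ}\ud t$. It preserves positivity, and $\tr\mathcal L(a)=\frac12\tr(Q^{-1}a)$. Thus
\[
\partial\bar\partial Q=\Lambda^*P\Lambda+\mathcal L(Q\Lambda^*\Lambda Q)-\mathcal L(H^*\Lambda\Lambda^*H).
\]
The three matrices on the right are positive. Since $HQ^{-1}H^*=P$, their traces are $\tr\Lambda^*P\Lambda$, $\frac12\tr\Lambda Q\Lambda^*$ and $\frac12\tr\Lambda^*P\Lambda$. Hence $\partial\bar\partial\tr Q=\frac12\cE$ and $|\partial\bar\partial Q|_1\le\frac32\cE$. The same bound for $P$ follows by transposing $H$, and $\partial\bar\partial H=0$.
\end{proof}

\begin{lem}\label{lem:energy}
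Suppose in addition that $H$ is defined and bounded on $\Omega$, is continuous up to $G$, and satisfies $\|H\|_1=\int_G|H|_1<\infty$. Put
\[
e_j(x)^2=\int_{\Omega'}\cE[H^{x,j}](z)\,(1+|z|)^{-2n-3}\ud z .
\]
Then $\sum_{j\in\mathbb Z}\int_Ge_j^2\lesssim\|H\|_1$.
\end{lem}

\begin{proof}
Let $\mu(y)=\int_G|H(x(iy))|_1\ud x$. The Poisson formula on complex lines gives $\mu(y+y')\le\mu(y)\le\|H\|_1$ for $y,y'\in Y$. If $z$ has height $y$, then $\int_G|H^{x,j}(z)|_1\ud x=\mu(q^{-j}y)$.

Fix $z_0\in\Omega'$ and let $R=1+|z_0|$ and $r=c/R$. For suitable $c$ and $C$, the heights on the ball $|z-z_0|<2r$ satisfy $y-y_0/2\in Y$ and $CRy_0-y\in Y$. Integrate $2\cE[H^{x,j}]=\Delta|H^{x,j}|_1$ against a bump function $\chi$ of this ball, and then integrate in $x$. Since $\int\Delta\chi=0$, we obtain
\[
\int_G\int_{|z-z_0|<r}\cE[H^{x,j}]\lesssim r^{2n-2}\big(\mu(q^{-j}y_0/2)-\mu(CRq^{-j}y_0)\big).
\]
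The sum of the right side over $j$ telescopes, and is $\lesssim r^{2n}R^2\log(2R)\|H\|_1$. Now cover $\Omega'$ by such balls with bounded overlap.
\end{proof}

We shall also use a Poincar\'e inequality. Fix a Euclidean ball $O_0\subset\Omega'$, and let $[u]$ be the mean of $u$ over $O_0$. There is $M_1\ge2n+3$ such that
\begin{equation}\label{eq:poin}
\int_{\Omega'}\big|u-[u]\big|^2(1+|z|)^{-M_1}\lesssim\int_{\Omega'}|\nabla u|^2(1+|z|)^{-2n-3}.
\end{equation}
To see this, apply the usual inequality on the convex sets $\Omega'\cap\{|z|<2^k\}$ and sum. All losses are powers of $2^k$.

\subsection{A reproducing formula}
Call a function on $\C^n$ \emph{admissible} if it is supported in $\Omega'$ and is $O((1+|z|)^{-L})$ for every $L$. The next lemma says that, up to terms containing $\partial\bar\partial F$, the part of $F$ at one scale is holomorphic plus antiholomorphic.

\begin{lem}\label{lem:rep}
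There are admissible functions $\kappa$, $\kappa_\alpha$ $(\alpha\in\mathcal I)$ and $\kappa_{\alpha\beta}$ such that
\begin{equation}\label{eq:rep}
\int(F-F\circ\delta_2)\kappa=\sum_{\alpha\in\mathcal I}\int\big(\kappa_\alpha\,\partial_\alpha F+\bar\kappa_\alpha\,\bar\partial_\alpha F\big)+\sum_{\alpha,\beta=1}^n\int\kappa_{\alpha\beta}\,\partial_\alpha\bar\partial_\beta F
\end{equation}
for $F\in C_c^\infty(\C^n)$. The function $\kappa$ is real and $\int\kappa=1$. The $\kappa_\alpha$ are Schwartz functions, and for every $z$ the map $x\mapsto\kappa_\alpha(x^{-1}z)$ is a test function with spectrum in a fixed compact set $K_0\subset\Gamma$.
\end{lem}

\begin{proof}
Let $\varphi$ be a real, even, smooth function with compact support that equals $1$ near the origin. Let $\eta\in C_c^\infty(2y_0+Y)$ be real with integral $1$. We write $\equiv$ for equality up to terms like the last sum in \eqref{eq:rep}.

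\emph{Setting} (T). Write $F(x+iy)=\int\widehat F(\xi,y)e^{ix\cdot\xi}\ud\xi$ and $(\theta,F)=\iint\theta\widehat F\ud\xi\ud y$. With $\lambda=y\cdot\xi$, define $\kappa$ by
\[
\int F\kappa=\iint\varphi(\xi)\eta(y)u(\xi,y)\ud\xi\ud y,\qquad
u=\cosh\lambda\,\widehat F-\frac{\sinh\lambda}{\lambda}\,y\cdot\nabla_y\widehat F .
\]
The left side of \eqref{eq:rep} then equals
\[
\iint\varphi(2\xi)\eta(y)\big(u(\xi,y)-u(\xi,2y)\big)+\iint\big(\varphi(\xi)-\varphi(2\xi)\big)\eta(y)u(\xi,y).
\]
The first term is $\equiv0$, because
\[
\frac{\ud}{\ud t}u(\xi,ty)=-4\,\frac{\sinh t\lambda}{\lambda}\sum_{\alpha,\beta}y_\alpha y_\beta\,\widehat{\partial_\alpha\bar\partial_\beta F}(\xi,ty).
\]
The second term is a real functional whose frequencies lie in an annulus. It can therefore be written as $\sum_\alpha(\theta_\alpha,\partial_\alpha F+\bar\partial_\alpha F)$, where $\theta_\alpha\in C_c^\infty((\R^n\setminus\{0\})\times(y_0+Y))$ and each $(\theta_\alpha,\cdot)$ is real.

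By a partition of unity in $\xi$, split $\theta_\alpha$ into one piece supported in $\Gamma$, which defines $\kappa_\alpha$, and finitely many pieces $\theta$ with small supports outside $\Gamma_0$. For each of the latter there is $v\in Y$ with $v\cdot\xi\le-1$ on the support. Integrating the derivative of $t\mapsto e^{tv\cdot\xi}\,\widehat{\partial_\alpha F}(\xi,y+tv)$ over $(0,\infty)$ gives
\[
(\theta,\partial_\alpha F)=2i\sum_\beta v_\beta(\theta',\partial_\alpha\bar\partial_\beta F),\qquad
\theta'(\xi,y)=\int_0^\infty e^{tv\cdot\xi}\theta(\xi,y-tv)\ud t .
\]
The function $\theta'$ and its derivatives decay exponentially in $y$, so $(\theta,\partial_\alpha F)\equiv0$. The terms with $\bar\partial_\alpha F$ are handled by complex conjugation.

\emph{Setting} (S). Let $\kappa^1(w)$ be the kernel just defined for the half-plane, with $y_0=1$. It is supported in $\im w\ge2$, and $\int\kappa^1e^{i\xi w}=\varphi(\xi)$. Put $\kappa(z)=\chi(z')\kappa^1(w)$, where $\chi$ is a radial bump function in the unit ball with integral $1$. Define $\kappa_n$ by
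\[
\int F\kappa_n=\int\eta(y)\,\theta^y(D)[F(\cdot+iyy_0)](0)\ud y,\qquad
\theta^y(\xi)=\frac{\varphi(\xi)-\varphi(4\xi)}{i\xi}\,e^{y\xi}\quad(\xi>0).
\]
It has the stated properties, and $\int\kappa_n\,\partial_ne^{i\xi w}=\varphi(\xi)-\varphi(4\xi)$ for $\xi\ge0$. The left side of \eqref{eq:rep} minus the first sum is therefore $\int Fk$, where $k$ is real, admissible, radial in $z'$, and annihilates $e^{i\xi w}$ for all $\xi\ge0$. It remains to write $k=\Delta_{z'}k_1+\Delta_wk_2$ with admissible $k_1,k_2$.

Let $k_0(w)=\int k(z',w)\ud z'$; it is supported in $\im w\ge2$. For fixed $w$, the function $k-\chi k_0$ is radial, has mean zero, and is supported in $|z'|^2\le\im w-1$. Its Newtonian potential $k_1$ in $z'$ vanishes outside this ball and is admissible.

Next let $k_2=\chi p$, where $p=\frac1{2\pi}\log|\cdot|*k_0$. Differentiating $\int k_0e^{i\xi w}=0$ at $\xi=0$ shows that $k_0$ annihilates all powers of $w$, and hence of $\bar w$. So $p$ decreases rapidly. If $\im a<2$, then $(w-a)^{-1}$ is an integral of the exponentials $e^{i\xi w}$ on $\supp k_0$. Thus $\nabla p(a)=0$, and $p$ vanishes for $\im a<2$. Hence $k_2$ is admissible.
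\end{proof}

By cutting off, \eqref{eq:rep} extends to smooth $F$ on $\Omega$ for which $F$, $\nabla F$ and $\partial\bar\partial F$ are integrable on $\Omega'$ against some power of $1+|z|$.

\section{Proof of Proposition \ref{prop:main}}\label{sec:main}
By homogeneity we may assume that $\eps$ is a small constant, to be fixed in Lemma \ref{lem:fact}. We must then show that $\re\langle h,B\rangle\le C\|h\|_1$.

Put $h_j(x)=\sum_{\alpha\in\mathcal I}\int\kappa_\alpha\,\partial_\alpha h^{x,j}$. The spectrum of $h_j$ lies in $q^jK_0$ and in the spectrum of $h$, so only finitely many $h_j$ are non-zero. By \eqref{eq:rep}, their sum telescopes to $h$. After a dilation we may assume that $h_j=0$ unless $1\le j\le J$. No estimate below depends on $J$.

Let $\gamma$ be a bounded, zero-free holomorphic function on $\Omega$ that is continuous and integrable on $G$. In (S) take $(i+w)^{-n-1}$. In (T) take $\prod_k(i+\xi_k\cdot z)^{-2}$, where the $\xi_k\in\Gamma_0$ form a basis. For small $t>0$ the function
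\[
H=\begin{pmatrix}h&t\gamma I\\t\gamma I&0\end{pmatrix}
\]
has invertible values and $\|H\|_1\le2\|h\|_1$. From now on we replace $B$ and $h$ by $B\oplus0$ and $h\oplus0$, and $2N$ by $N$.

\subsection{The symbol at one scale}
We say that an operator is \emph{of scale $j$} if its kernel is scalar and is $O(2^{jm}(1+2^jd(x,x'))^{-L})$ for every $L$. We use the same term for a direct sum of two such operators.

\begin{lem}\label{lem:scale}
Let $\theta\in C_c^\infty(\Gamma)$. Then $\|\theta_kB\|_\infty\lesssim\eps$. For every ball $O\subset G$ of radius $2^{-j}$ and every unit vector $v$,
\[
\sum_{k\ge j}\int_O\big(|(\theta_kB)v|^2+|(\theta_kB)^*v|^2\big)\lesssim\eps^2|O|.
\]
\end{lem}

\begin{proof}
Condition \eqref{eq:hyp} is invariant under translations, dilations and transposition. Choose $0\le\psi\in C_c^\infty(\Gamma)$ that is positive on $\frac12\supp\theta$. The formula for the kernels gives $K_\psi^2=K_{\psi'}$, where $\psi'>0$ on $\supp\theta$. Testing \eqref{eq:hyp} on multiples of $K_\psi(\cdot,x)$ gives $|\psi'(D)B(x)|\lesssim\eps$. Applying $(\theta/\psi')(D)$ proves the first claim.

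For the second, let $j=0$ and choose a scalar test function $\phi$ with $|\phi|\ge1$ on $O$. By \eqref{eq:hyp} and almost orthogonality,
\[
\sum_k\|\theta_k(\bar\phi Bv)\|_{L^2}^2\lesssim\eps^2 .
\]
Let $\theta'\in C_c^\infty(\Gamma)$ equal $1$ near $\supp\theta$. Since spectra add, $\theta_k(\bar\phi B)=\theta_k(\bar\phi\,\theta_k'B)$ for all $k$ larger than a constant. As $\phi$ is Lipschitz, this differs from $\bar\phi\,\theta_kB$ by $O(2^{-k}\eps)$. The remaining $k$ are covered by the first claim. The estimate for the adjoint follows by transposition.
\end{proof}

Fix a real $\theta\in C_c^\infty(\Gamma)$ equal to $1$ on $K_0$, and put $A_j=\theta_j$. Fix $\theta'\in C_c^\infty(\Gamma)$ equal to $1$ on $\supp\theta+[0,1]\supp\theta$, and put $B_j=\theta_j'B$.

Let $S_0$ be a convolution with a Schwartz kernel that fixes the constants and the ranges of all $A_i$ with $i\le0$, and let $S_j$ be its dilates. In (T) take a multiplier $\psi(D)$ with $\psi=1$ on a large ball. In (S), by the mean value property, we may take $S_0f(x)=\int f(xg)k(g)\ud g$ with
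\[
k(a,s)=\frac{\chi(a)}{2\pi}\int\psi(\xi)e^{\xi|a|^2-i\xi s}\ud\xi .
\]
With a bar denoting conjugation of the kernel, define
\[
\bA_j=\begin{pmatrix}A_j&0\\0&\bar A_j\end{pmatrix},\qquad
\bS_j=\begin{pmatrix}S_j&0\\0&\bar S_j\end{pmatrix},\qquad
\bB=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},
\]
and define $\bB_j$ from $B_j$ in the same way. Let $b_j$ be the function obtained by applying $\bA_j$ to $\bB$, or equivalently to $\bB_j$. Its values are Hermitian.

If $K$ is of scale $l$, then Cauchy--Schwarz and Lemma \ref{lem:scale} give
\begin{equation}\label{eq:emb}
\sum_{k\ge l}\|\bB_kKu\|_{L^2}^2\lesssim\sum_{k\ge l}\iint\frac{2^{lm}\,|\bB_k(x)u(x')|^2}{(1+2^ld(x,x'))^{m+1}}\ud x\ud x'\lesssim\eps^2\|u\|_{L^2}^2 .
\end{equation}

\subsection{The triangular factorization}
Let $M>m$ be a large integer. It depends only on the setting and is specified in Subsection \ref{ss:pair}.

\begin{lem}\label{lem:fact}
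If $\eps$ is small enough, then there are operators $L_j$ and $L_j'$, $1\le j\le J$, with matrix kernels satisfying
\begin{equation}\label{eq:ker}
|L_j(x,x')|+|L_j'(x,x')|\lesssim2^{jm}(1+2^jd(x,x'))^{-M},
\end{equation}
such that the functions $a_j(x)=\int L_j(x,x')\ud x'$ have the following properties.
\begin{enumerate}
\item For $i\ge0$ and every ball $O$ of radius $2^{-i}$, we have $\big|\sum_{j>i}\int_Oa_j^*a_j\big|\lesssim|O|$.
\item If $\Psi_j$ are integrable matrix functions with $\bA_j\Psi_j=\Psi_j$, and $\Xi_j=\sum_{1\le i\le j}\Psi_i$, then
\[
\sum_{j=1}^J\langle\Psi_j,b_j\rangle=\sum_{j=1}^J\langle L_j'\Psi_j-L_j\Xi_{j-1},\,a_j\rangle .
\]
\end{enumerate}
\end{lem}

\begin{proof}
On $\bigoplus_{k=j}^JL^2(G;\C^{2N})$ consider the self-adjoint operator
\[
\cH_j=(\bA_k\bB\bA_l)_{k,l}=(\bA_k\bB_{\max(k,l)}\bA_l)_{k,l}.
\]
The two expressions agree because spectra add. The first one, together with \eqref{eq:hyp} and the almost orthogonality of the $A_k$, gives $\|\cH_j\|\lesssim\eps$.

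\emph{Locality.} For operators between Hilbert space valued $L^2$ spaces on $G$, put
\[
\|T\|_{(j)}=\sup_{\emptyset\ne\Sigma\subset G}\|\varpi T\varpi^{-1}\|,\qquad\varpi=(1+2^jd(\cdot,\Sigma))^M .
\]
This norm is submultiplicative and dominates the operator norm. For $k\ge j$ we have $\varpi\bA_k\varpi^{-1}=\bA_k+E_k$, where $2^{k-j}E_k$ is of scale $k$, uniformly in $\Sigma$. For $k\ge l$, the $(k,l)$ entry of $\varpi\cH_j\varpi^{-1}-\cH_j$ is
\[
E_k\bB_k(\bA_l+E_l)+\bA_k\bB_kE_l .
\]
By Lemma \ref{lem:scale} and \eqref{eq:emb}, the column formed by these entries for fixed $l$ has norm $\lesssim2^{j-l}\eps$. This is summable in $l$. The entries with $k<l$ are estimated row by row, after taking adjoints. The same argument applies to the column $\mathcal C_j=(\bA_k\bB_k\bS_j)_{k\ge j}$. Hence
\[
\|\cH_j\|_{(j)}+\|\mathcal C_j\|_{(j)}\lesssim\eps .
\]
We fix $\eps$ so that the left side is at most $1/4$.

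\emph{Factorization.} Let $\cT_j=I-\cH_j$, and let $\iota_j$ be the inclusion of the $j$th summand. Set
\[
W_j=(\iota_j^*\cT_j^{-1}\iota_j)^{-1/2},\qquad V_j=W_j\iota_j^*\cT_j^{-1}.
\]
The Neumann and binomial series give $\|W_j\|_{(j)}+\|V_j\|_{(j)}\lesssim1$. Let $V$ be the upper triangular operator with rows $V_j$, each extended by zero to the summands $k<j$. Its diagonal entries $W_j^{-1}$ are invertible. Since $V_j\cT_j=W_j\iota_j^*$, we have $V\cT_1V^*=I$. Therefore $V^*V=\cT_1^{-1}$, and in particular $\|V\|\le2$.

Define $L_j=V_j\mathcal C_j\bS_j$ and $L_j'=\bS_jW_j\bS_j$. The two series show that $W_j-I$ and $V_j-\iota_j^*$ have $\bA_j$ as a left factor. Since $\bS_j\bA_j=\bA_j$, both $L_j$ and $L_j'$ have the form $\bS_jT\bS_j$ with $\|T\|_{(j)}\lesssim1$. Taking $\Sigma=\{x'\}$, we see that the kernel of such an operator is bounded by
\[
\|\varpi^{-1}\bS_j(x,\cdot)\|_{L^2}\,\|T\|_{(j)}\,\|\varpi\,\bS_j(\cdot,x')\|_{L^2}.
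\]
This proves \eqref{eq:ker}.

For the same reason, the entries of $\cT_1-I$ and $V-I$ have kernels that are $O((1+d)^{-M})$. Here the constant may depend on $J$. We use this only to extend our operator identities to $L^1$ and $L^\infty$. As $\bS_j$ fixes constants, we get $(a_j)_j=Vb$, where $b=(b_k)_k$.

\emph{Proof of} (2). Write $\Psi=(\Psi_j)_j$. We have $\langle\Psi,b\rangle=\langle V\cT_1\Psi,Vb\rangle$, and
\[
(V\cT_1\Psi)_j=V_j\Big(\cT_j(\Psi_k)_{k\ge j}-(\bA_k\bB_k\Xi_{j-1})_{k\ge j}\Big)=W_j\Psi_j-L_j\Xi_{j-1},
\]
because $\bS_j\Xi_{j-1}=\Xi_{j-1}$. Finally $W_j\Psi_j=L_j'\Psi_j$.

\emph{Proof of} (1). Fix a unit vector $v$, and split $(b_kv)_{k>i}$ into its restrictions to $2O$ and to the annuli $2^{l+1}O\setminus2^lO$, $l\ge1$. By Lemma \ref{lem:scale}, the first piece has squared $L^2$ norm $\lesssim|O|$, and we use $\|V\|\le2$. The $l$th annular piece has squared norm $\lesssim2^{lm}|O|$. Since $\|V_j\|_{(j)}\lesssim1$, its image under $V_j$ has norm $\lesssim2^{-(j-i+l)M}2^{lm/2}|O|^{1/2}$ in $L^2(O)$. These bounds are summable over $l\ge1$ and $j>i$.
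\end{proof}

\subsection{The pairing}\label{ss:pair}
Let $\rho$, $X_\alpha$ and $e_j$ be associated with $H$ as in Lemmas \ref{lem:matrix} and \ref{lem:energy}. For $\alpha\in\mathcal I$, the matrix $X_\alpha$ that belongs to $H^{x,j}$ is $q^{-j}X_\alpha^{x,j}$. Define
\[
\Psi_j(x)=q^{-j}\sum_{\alpha\in\mathcal I}\int\Big(\kappa_\alpha\,(X_\alpha\rho)^{x,j}+\bar\kappa_\alpha\,(X_\alpha^*\rho)^{x,j}\Big).
\]
This function is integrable, by Cauchy--Schwarz and Lemma \ref{lem:energy}. The lower block row of $X_\alpha\rho$ and the upper block row of $X_\alpha^*\rho$ vanish. So the spectral property of $\kappa_\alpha$ gives $\bA_j\Psi_j=\Psi_j$. Put
\[
\rho_j(x)=\int\kappa\,\rho^{x,j},\qquad\cR_0=\rho_0,\qquad
\cR_j(x)=\sum_{\alpha,\beta}\int\kappa_{\alpha\beta}\,\partial_\alpha\bar\partial_\beta(\rho^{x,j})\quad(j\ge1).
\]
By Lemma \ref{lem:matrix}, $\Psi_j(x)+\Psi_j(x)^*$ is the first sum in \eqref{eq:rep} for $F=\rho^{x,j}$. This has two consequences. First,
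\[
\Xi_{j-1}+\Xi_{j-1}^*=\rho_{j-1}-\sum_{0\le i<j}\cR_i .
\]
Second, the part of $\Psi_j+\Psi_j^*$ that pairs with $b_j$ consists of $h_j$ and $h_j^*$. As $b_j$ is Hermitian, $\re\sum_j\langle\Psi_j,b_j\rangle=\re\langle h,B\rangle$. Now write
\[
L_j'\Psi_j-L_j\Xi_{j-1}=Z_j-a_j\Xi_{j-1},
\]
where
\[
Z_j(x)=\int L_j'(x,x')\Psi_j(x')\ud x'-\sum_{1\le i<j}\int L_j(x,x')\big(\Psi_i(x')-\Psi_i(x)\big)\ud x'.
\]
With $\mathcal M_i=\sum_{j>i}a_j^*a_j$, Lemma \ref{lem:fact}(2) becomes
\begin{equation}\label{eq:key}
2\re\langle h,B\rangle=\int_G\sum_{j=1}^J\Big(2\re\tr(Z_ja_j^*)-\tr(a_j\rho_{j-1}a_j^*)\Big)+\sum_{i=0}^{J-1}\int_G\tr(\mathcal M_i\cR_i).
\end{equation}

We shall change base points by the formula $F^{x',i}=F^{x,i}\circ g$, where $g=\delta_{2^i}(x^{-1}x')$. Note that $g$ is an affine map whose coefficients are polynomials in the coordinates of $g$, and $d(g,0)=2^id(x,x')$.

\emph{The last sum in \eqref{eq:key}.} Let $i\ge1$, and let $x,x'$ lie in a ball $O$ of radius $2^{-i}$. Then $\cR_i(x')$ is an integral of the matrices $\partial_\alpha\bar\partial_\beta(\rho^{x,i})$ against scalar functions that are admissible uniformly in $x'$. Since $\mathcal M_i\ge0$, Lemma \ref{lem:fact}(1) gives $|\int_O\phi\mathcal M_i|\lesssim\|\phi\|_\infty|O|$ for scalar $\phi$. Lemma \ref{lem:matrix} therefore yields
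\[
\Big|\int_O\tr(\mathcal M_i\cR_i)\Big|\lesssim|O|\,e_i(x)^2 .
\]
Average over $x\in O$, and sum over a cover of $G$ with bounded overlap. By Lemma \ref{lem:energy}, the terms with $i\ge1$ contribute $O(\|H\|_1)$. So does the term $i=0$, by the same argument with $|\rho|_1=2|H|_1$.

\emph{The first integral in \eqref{eq:key}.} We estimate the integrand at a fixed $x$, and write $e_i=e_i(x)$. Fix $j$, put $a=a_j(x)$, and note that $|a|\lesssim1$. Let
\[
u_i=\big|a\,(\rho^{x,i})^{1/2}\big|_2,\qquad\nu_j=[u_{j-1}],
\]
and let $\|\cdot\|_*$ be the norm of $L^2(\Omega',(1+|z|)^{-M_1})$. Lemma \ref{lem:matrix} and \eqref{eq:poin} give $\|u_i-[u_i]\|_*\lesssim e_i$. Since $u_{i-1}=u_i\circ\delta_2$, also $|[u_{i-1}]-[u_i]|\lesssim e_i$. Hence
\begin{equation}\label{eq:u}
\|u_i\|_*\lesssim\nu_j+\sum_{k=i}^je_k,\qquad i\le j .
\end{equation}
Expanding the square around $\nu_j$ and using $\int\kappa=1$, we also find
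\begin{equation}\label{eq:good}
\tr(a\rho_{j-1}a^*)=\int\kappa\,u_{j-1}^2\ge\nu_j^2-C\nu_je_{j-1}-Ce_{j-1}^2 .
\end{equation}

It remains to bound $\tr(Z_ja^*)$. For any matrices $c$ and $X$,
\[
|\tr(cX\rho a^*)|\le|c|\,|X\rho^{1/2}|_2\,|a\rho^{1/2}|_2 .
\]
Since $\kappa_\alpha$ is a Schwartz function, there is $M_2$ such that
\[
|\kappa_\alpha(g^{-1}z)-\kappa_\alpha(z)|\lesssim t(1+t)^{M_2}(1+|z|)^{-M_1},\qquad t=d(g,0).
\]
Changing the base point and using Cauchy--Schwarz, we obtain, with $t=2^id(x,x')$,
\begin{align*}
\big|\tr\big(c\,\Psi_i(x)a^*\big)\big|&\lesssim|c|\,e_i\|u_i\|_*,\\
\big|\tr\big(c\,(\Psi_i(x')-\Psi_i(x))a^*\big)\big|&\lesssim|c|\,t(1+t)^{M_2}e_i\|u_i\|_* .
\end{align*}
We take $M\ge M_2+m+2$. Then \eqref{eq:ker} and \eqref{eq:u} give
\begin{equation}\label{eq:bad}
|\tr(Z_ja^*)|\lesssim\sum_{1\le i\le j}2^{i-j}e_i\Big(\nu_j+\sum_{k=i}^je_k\Big).
\end{equation}

Put $\nu^2=\sum_j\nu_j^2$ and $e^2=\sum_je_j^2$. By \eqref{eq:good} and \eqref{eq:bad}, the integrand is at most
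\[
-\nu^2+C\nu e+Ce^2\le C'e^2 .
\]
Lemma \ref{lem:energy} now gives $\re\langle h,B\rangle\le C\|H\|_1\le2C\|h\|_1$. Proposition \ref{prop:main} is proved.

\section{Proof of Theorem \ref{thm:riesz}}
Let $u,f$ belong to the class on which the commutators were defined, and put
\[
\beta_t(u,f)=\int\langle BU_tu,U_tf\rangle .
\]
The form $\beta_t-\beta_0$ has norm $\|[B,U_t]\|$. Differentiating in $t$ shows that
\begin{equation}\label{eq:gen}
\sup_{t\ne0}|t|^{-1}\|[B,U_t]\|\sim\max_j\|[B,R_j]\| .
\end{equation}

We record two facts about $t\mapsto\beta_t(u,f)$ for fixed $u$ and $f$. First, it is $O((1+|t|)^{1/2})$. Indeed, it involves only a band-limited part of finitely many $\BMO$ functions, which is $O((1+|x|)^{1/2})$, while $\|(1+|x|)U_tu\|_{L^2}=O(1+|t|)$. Second, its Fourier transform in $t$ is supported in the set of differences $\eta/|\eta|-\xi/|\xi|$ with $\eta\in\supp\widehat u$ and $\xi\in\supp\widehat f$.

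\subsection{The lower bounds}
Suppose that $\|[B,U_t]\|\le|t|^s$ for all $t$, where $0<s\le1$. Let $\widehat f$ be supported in $\Gamma(v,r/2)$ and $\widehat u$ in $-\Gamma(v,r/2)$. Take a Schwartz function $k$ on $\R$ with $\int k=1$ and $\supp\widehat k\subset(-1,1)$. The second fact gives $\int k(\tau)\beta_{\tau v/r}(u,f)\ud\tau=0$, and so
\[
|\beta_0(u,f)|\le\int|k(\tau)|\,|(\beta_{\tau v/r}-\beta_0)(u,f)|\ud\tau\lesssim r^{-s}\|u\|_{L^2}\|f\|_{L^2}.
\]
Thus every finite section of $B$ satisfies \eqref{eq:hyp} for the cone $\Gamma(v,r/2)$, with $\eps\lesssim r^{-s}$.

There is a linear map that takes the closure of $\Gamma(v,r)$ onto $\Gamma_0=\{\xi_1\ge|\xi'|\}$, and takes $\Gamma(v,r/2)$ onto a cone containing $\Gamma=\{2\xi_1>|\xi'|\}$. Proposition \ref{prop:main} is invariant under linear changes of variables. It therefore gives
\[
|\langle h,B\rangle|\le C_nr^{-s}\|h\|_1
\]
for all finite matrices $h$ with $\widehat h\in C_c^\infty(\Gamma(v,r))$. By the Hahn--Banach theorem, this functional is represented by some $\Phi\in L^\infty(\R^n;\mathcal B(\ell^2))$ of norm at most $C_nr^{-s}$. Hence $\omega_B(r)\le C_nr^{-s}$. Together with \eqref{eq:gen}, this proves the lower bounds for the commutators in \eqref{eq:riesz} and \eqref{eq:group}.

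\subsection{The upper bounds}
Let $k$ be a Schwartz function on $\R^n$ such that $\widehat k=1$ on $|\xi|\le2$ and $\widehat k=0$ on $|\xi|\ge3$. Put
\[
\beta_t^j=\int k(\tau)\beta_{t+2^j\tau}\ud\tau,\qquad\gamma_t^j=\beta_t^j-\beta_t^{j+1},\qquad j\ge-1 .
\]
Then $\beta^{-1}_t=\beta_t$. For fixed $t,u,f$, the first fact gives
\[
(\beta_t^j-\beta_0^j)(u,f)=\int\big(k(\tau-2^{-j}t)-k(\tau)\big)\beta_{2^j\tau}(u,f)\ud\tau=O(2^{-j/2}).
\]
Consequently $\beta_t-\beta_0=\sum_j(\gamma_t^j-\gamma_0^j)$.

To estimate $\gamma_t^j$, decompose $\widehat u$ and $\widehat f$ by a smooth partition of unity on the sphere, subordinate to caps of diameter at most $2^{-j}/10$. Only pairs of caps whose centres $\vartheta,\vartheta'$ satisfy $\frac45 2^{-j}\le|\vartheta-\vartheta'|\le4\cdot2^{-j}$ contribute. Each cap occurs in boundedly many such pairs. If $v=(\vartheta-\vartheta')/|\vartheta-\vartheta'|$, then
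\[
v\cdot\vartheta=-v\cdot\vartheta'=\tfrac12|\vartheta-\vartheta'| ,
\]
so the two caps lie in $\pm\Gamma(v,2^{-j-2})$. For this pair we may replace $B$ by any bounded $\Phi$ with $\widehat\Phi=\widehat B$ on the cone that contains the cap belonging to $f$. By Cauchy--Schwarz,
\[
|\gamma_t^j(u,f)|\lesssim\omega_B(2^{-j-2})\|u\|_{L^2}\|f\|_{L^2},
\]
uniformly in $t$. As a function of $t$, $\gamma_t^j(u,f)$ has frequencies of size at most $3\cdot2^{-j}$. Bernstein's inequality and the monotonicity of $\omega_B$ give
\[
\|[B,U_t]\|\lesssim\sum_{j\ge-1}\min(1,2^{-j}|t|)\,\omega_B(2^{-j-2})\lesssim\int_0^1\min(1,r|t|)\,\omega_B(r)\frac{\ud r}r .
\]
This proves the remaining half of \eqref{eq:group} and, by \eqref{eq:gen}, of \eqref{eq:riesz}.

\begin{rem}
The lower bound extends to the higher order commutators $C_B^k(T)=[B,C_B^{k-1}(T)]$, $C_B^0(T)=T$, considered in \cite{LL}, provided that $B$ has normal values. Let $B$ be bounded and normal. Then $E(\zeta)=\exp(\bar\zeta B-\zeta B^*)$ is unitary, and $F(\zeta)=E(\zeta)R_jE(\zeta)^*$ satisfies $\|\bar\partial^lF(\zeta)\|=\|C_B^l(R_j)\|$ for all $\zeta\in\C$. Splitting $F$ into low and high frequencies gives the Landau--Kolmogorov inequality
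\[
\|\bar\partial F\|_\infty\le C_k\|F\|_\infty^{1-1/k}\|\bar\partial^kF\|_\infty^{1/k}.
\]
Hence $\sup_rr\,\omega_B(r)\le C_{n,k}\max_j\|C_B^k(R_j)\|^{1/k}$. Normality cannot be dropped, since $C_B^2(R_j)=0$ when $B$ is a strictly upper triangular $2\times2$ matrix.
\end{rem}

\section{Proof of Theorem \ref{thm:ball}}
The case $n=1$ is due to Page and Sarason, so let $n\ge2$. The inequality $\|\mathsf H_B\|\le\|\Phi\|_\infty$ follows from Cauchy--Schwarz. For the converse, by the Hahn--Banach theorem it suffices to show that
\begin{equation}\label{eq:ball}
\Big|\lim_{r\to1}\int\tr\big(h(\zeta)B(r\zeta)^*\big)\ud\sigma(\zeta)\Big|\le C_n\|\mathsf H_B\|\int|h|_1\ud\sigma
\end{equation}
for every finite matrix $h$ of holomorphic polynomials. Passing to a finite section of $B(r\,\cdot)$ does not increase $\|\mathsf H_B\|$. So we may assume that $B$ is a finite matrix that is continuous on the closed ball.

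We work in setting (S). The Cayley transform
\[
\mathbf c(z',w)=\Big(\frac{2z'}{i+w},\frac{i-w}{i+w}\Big)
\]
maps $\Omega$ onto $\mathbb B_n$. After normalizing Haar measure, $\int F\ud\sigma=\int_G(F\circ\mathbf c)\,|i+w|^{-2n}$, and $f\mapsto(i+w)^{-n}f\circ\mathbf c$ is a unitary map from $H^2(\mathbb B_n)$ onto $H^2(\Omega)$; see \cite[Chapter XII]{St}. Put
\[
\widetilde B=\Big(\frac{\overline{i+w}}{i+w}\Big)^nB\circ\mathbf c,\qquad\widetilde h=(i+w)^{-2n}h\circ\mathbf c .
\]
Then $\widetilde B$ is bounded and satisfies \eqref{eq:hyp} with $\eps=\|\mathsf H_B\|$. Moreover $\|\widetilde h\|_1=\int|h|_1\ud\sigma$ and $\langle\widetilde h,\widetilde B\rangle=\int\tr(hB^*)\ud\sigma$.

Thus \eqref{eq:ball} follows from Proposition \ref{prop:main}, once we know that $\widetilde h$ is an $L^1$ limit of test functions. Its entries are linear combinations of the functions
\[
(z')^{\mathbf k}\int_0^\infty\xi^{a-1}e^{-\xi}e^{i\xi w}\ud\xi,\qquad a\ge2n+|\mathbf k| .
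\]
Decompose the integral smoothly into dyadic pieces $\xi\sim2^j$. Each piece is a test function, and by scaling its $L^1$ norm is $O(2^{j(a-n-|\mathbf k|/2)}e^{-c2^j})$. These norms are summable over $j\in\mathbb Z$, which proves \eqref{eq:ball}.

Finally, consider the contraction
\[
\pi:H^2(\mathbb B_n;\ell^2)\,\widehat\otimes\,H^2(\mathbb B_n;\ell^2)\to H^1(\mathbb B_n;S_1),\qquad\pi(f\otimes g)=fg^{\mathsf T},
\]
defined on the projective tensor product. Every functional on $H^1(\mathbb B_n;S_1)$ is the pairing with some bounded $\Phi$. If $B$ is the Szeg\H o projection of $\Phi$, then the image of this functional under $\pi^*$ has norm $\|\mathsf H_B\|$. By \eqref{eq:ball}, $\pi^*$ is bounded below, so $\pi$ is onto. Hence each $h\in H^1(\mathbb B_n;S_1)$ can be written as
\[
h=\sum_kf_kg_k^{\mathsf T},\qquad\sum_k\|f_k\|_{H^2}^2=\sum_k\|g_k\|_{H^2}^2\le2C_n\|h\|_{H^1(\mathbb B_n;S_1)}.
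\]
Let $h_1$ have columns $f_k$ and let $h_2$ have rows $g_k^{\mathsf T}$. Then $h=h_1h_2$ is the required factorization.

\end{document}
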